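# A g-theorem for broken circuit complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $g$-vector of the broken circuit complex of every loopless matroid is an $O$-sequence. This answers the remaining part of a question asked by Swartz in 2003, and gives new inequalities for chromatic polynomials. We also show that the $g$-vector is monotone under rank-preserving weak maps. Both results follow from a hard Lefschetz injectivity theorem for the Orlik–Solomon algebra.

## 1. Introduction

Let $M$ be a loopless matroid of rank $r\ge1$ on a linearly ordered set $E$. A *broken circuit* is a circuit with its least element removed. The *broken circuit complex* $BC(M)$ consists of the sets containing no broken circuit. Its $h$-vector does not depend on the order, since it is determined by the characteristic polynomial:
$$\chi_M(q)=\sum_i(-1)^i\,h_i(M)\,(q-1)^{r-i}.$$
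The last nonzero entry is $h_s$, where
$$s=s(M)=r-\#\{\text{connected components of }M\}.$$
Put $g_0=1$ and $g_i=h_i-h_{i-1}$.

An *order ideal* is a nonempty set of monomials closed under taking divisors. An *$O$-sequence* counts the monomials of an order ideal by degree. By Macaulay's theorem, nonnegative integers $1=a_0,a_1,\dots$ form an $O$-sequence exactly when $a_{i+1}\le a_i^{\langle i\rangle}$ for all $i\geq1$, where $a^{\langle i\rangle}$ is Macaulay's pseudopower.

Swartz [Sw, §5] asked whether every broken circuit complex satisfies the inequalities of the $g$-theorem:

1. $h_0\le h_1\le\dots\le h_{\lfloor s/2\rfloor}$;
2. $h_i\le h_{s-i}$ for $i\le s/2$;
3. $g_{i+1}\le g_i^{\langle i\rangle}$ for $1\le i<s/2$.

### Previous results

The $h$-vector itself is an $O$-sequence, because $BC(M)$ is shellable (see [Bj]).

The $h$-vectors of independence complexes form a proper subclass of those of broken circuit complexes [Br2, Sw]. For this subclass, Chari [Ch] proved (1) and (2). Inequality (3) was proved by Hausel and Sturmfels [HS] for rationally representable matroids, and by Swartz [Sw] for all independence complexes. Swartz used a Lefschetz element in an Artinian reduction of the face ring. He also showed that no such element exists for the broken circuit complexes of $K_{2,n}$ with $n\ge5$.

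For broken circuit complexes, Juhnke-Kubitzke and Le [JL] showed that (1) and (2) hold on any minor-closed class on which $h$ is unimodal. Log-concavity of $h$ was proved by Huh [Hu] for matroids representable in characteristic zero, and by Ardila, Denham and Huh [ADH] for all matroids. So (1) and (2) are known. To my knowledge, (3) has remained open, even for graphs.

### New results

**Theorem A.** *For every loopless matroid $M$ there is an order ideal $\Gamma$ in variables $y_0,y_1,\dots$, with exactly $h_i(M)$ monomials of each degree $i$, such that*
$$u\in\Gamma,\quad \deg u=i\le s/2\quad\Longrightarrow\quad y_0^{\,s-2i}\,u\in\Gamma .$$
*Consequently $(g_0,\dots,g_{\lceil s/2\rceil})$ is an $O$-sequence, and (1), (2) and (3) all hold.*

This applies in particular to chromatic and flow polynomials of graphs, and to $h$-vectors of Orlik–Terao algebras.

Inequality (3) does not follow from the numerical properties listed above. The sequence $(1,5,9,15,20,20,10)$ is a log-concave $O$-sequence satisfying (1) and (2). It has $g_3=6>5=g_2^{\langle2\rangle}$, so Theorem A excludes it.

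We also prove a relative form of (1) and (2).

**Theorem B.** *Let $M$ and $M'$ be loopless matroids of the same rank on the same set, and suppose every independent set of $M'$ is independent in $M$. Put $\delta_i=h_i(M)-h_i(M')$ and $s=s(M)$. Then*
$$0\le\delta_i\le\delta_j\qquad\text{for }0\le i\le j\le s-i .$$
*In particular, $g_i(M')\le g_i(M)$ for $i\le\lceil s/2\rceil$.*

The inequality $\delta_i\ge0$ already follows from Stanley's monotonicity theorem [St]. The new part is $\delta_i\le\delta_j$.

### Method

We adapt the strategy by which Le [Le] characterized the matroids with symmetric $h$-vector. He obtains inequalities from an order-independent algebra with the same $h$-vector as $BC(M)$. He then argues by induction, treating parallel connections as products and removing series elements by deletion and contraction.

Le's algebra is the Orlik–Terao algebra. It exists only for representable matroids, and it can fail to have a Lefschetz element (Section 7). We use the Orlik–Solomon algebra instead, with a Lefschetz operator suited to exterior algebras. The main steps are that the Lefschetz property passes to tensor products (Proposition 3.2), and that the basepoint of a suitable parallel connection can then be deleted (Lemma 5.2). The proof uses neither log-concavity nor the Hodge theory of matroids.

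The use of short exact sequences follows [Sw]. Exterior Lefschetz conditions for spheres appear, in the language of algebraic shifting, in [Ka, Mu].

All vector spaces are over $\mathbb C$. "Open" means Zariski open, and "generic" means "in a nonempty open set".

## 2. Lefschetz systems

A *system of level $d$* is a finite-dimensional graded vector space $X=X_0\oplus\dots\oplus X_d$ with operators $\theta_1,\dots,\theta_{d+1}$ of degree one, such that $\theta_j\theta_k=-\theta_k\theta_j$ for all $j,k$. In particular $\theta_j^2=0$. Define integers $h_i(X)$ by
$$\sum_i(\dim X_i)\,t^i=\sum_{i=0}^d h_i(X)\,t^i(1+t)^{d-i}.$$
For $0\le i\le d$ put
$$R_i=\theta_1X_{i-1}+\dots+\theta_{d+1-i}X_{i-1},\qquad H_i(X)=X_i/R_i ,$$
and put $H_i(X)=0$ otherwise. Note that the number of operators divided out depends on the degree.

Since $\theta_{d+1-i}R_i\subseteq R_{i+1}$, the operator $\theta_{d+1-i}$ induces a map
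$$L\colon H_i(X)\to H_{i+1}(X).$$
Thus $H(X)=\bigoplus_iH_i(X)$ is a graded $\mathbb C[L]$-module. It is a direct sum of *strings*. A string $[a,b]$ has a basis $u,Lu,\dots,L^{b-a}u$, where $\deg u=a$ and $L^{b-a+1}u=0$.

**Definition.** The system is *regular* if $\dim H_i(X)=h_i(X)$ for all $i$. It is *$s$-Lefschetz* if it is regular and
$$L^{s-2i}\colon H_i(X)\to H_{s-i}(X)$$
is injective for all $i\le s/2$.

The injectivity condition says exactly that $a+b\ge s$ for every string $[a,b]$. So an $s$-Lefschetz system is $s'$-Lefschetz for all $s'\le s$.

**Shifts.** Let $X(-1)$ be $X$ with all degrees raised by one. Regard it as a system of level $d+1$, using any further anticommuting operator $\theta_{d+2}$. Then $H(X(-1))=H(X)(-1)$ as $\mathbb C[L]$-modules. Hence shifting preserves regularity, and it turns an $s$-Lefschetz system into an $(s+2)$-Lefschetz system.

**Standard systems.** For $0\le a\le b\le d$ let
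$$Z_{a,b}=\Lambda(z_1,\dots,z_{d+1-a})\big/(z_{d+1-b}\,z_{d+2-b}\cdots z_{d+1-a}),$$
where $\Lambda$ denotes the exterior algebra and the element $1$ is placed in degree $a$. Let $\theta_j$ be multiplication by $z_j$ for $j\le d+1-a$, and zero otherwise.

The Hilbert series of $Z_{a,b}$ is $\sum_{i=a}^bt^i(1+t)^{d-i}$. For $a\le i\le b$, the space $H_i$ has the single basis vector $z_{d+2-i}\cdots z_{d+1-a}$, and all other $H_i$ vanish. So $Z_{a,b}$ is regular, with the single string $[a,b]$.

The next lemma shows that every regular system degenerates to a sum of standard ones.

**Lemma 2.1.** *Let $(X,\theta)$ be a system of level $d$ with strings $[a_k,b_k]$.*

*(a) We have $\dim X\le\sum_i2^{d-i}\dim H_i(X)$. Hence $X$ is regular as soon as $\dim H_i(X)\le h_i(X)$ for all $i$.*

*(b) Suppose $X$ is regular. Then there are systems $(X,\theta(\tau))$, depending polynomially on $\tau\in\mathbb C$, such that $(X,\theta(0))\cong\bigoplus_kZ_{a_k,b_k}$ and*
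$$\theta_j(\tau)=\tau^jD_\tau^{-1}\theta_jD_\tau\qquad(\tau\neq0),$$
*where $D_\tau$ is a graded linear automorphism of $X$.*

*Proof.* Define $w_0=0$ and $w_{i+1}=w_i+(d+1-i)$. For $J\subseteq[d+1]$, let $\theta_J$ be the ordered product of the $\theta_j$ with $j\in J$, and let $\sigma(J)=\sum_{j\in J}j$. Define an increasing filtration by
$$F_pX_n=\operatorname{span}\{\theta_Jx:\ x\in X_i,\ |J|=n-i,\ \sigma(J)+w_i\le p\}.$$
Then $\theta_jF_p\subseteq F_{p+j}$ and $F_{w_n}X_n=X_n$. We claim that
$$F_{w_n-1}X_n=R_n .$$
If $j\le d+1-n$, then $j+w_{n-1}<w_n$. This gives the inclusion $\supseteq$. Conversely, if $|J|=n-i$ and $J$ misses $[d+1-n]$, then
$$\sigma(J)\ge(d+2-n)+\dots+(d+1-i)=w_n-w_i .$$
So every spanning vector of $F_{w_n-1}X_n$ involves some $\theta_j$ with $j\le d+1-n$. This proves the claim.

Let $\bar X=\bigoplus_pF_p/F_{p-1}$, with induced operators $\bar\theta_j$ that raise the weight $p$ by $j$. The part of $\bar X_i$ of weight $w_i$ is $H_i(X)$, and no larger weight occurs in $\bar X_i$. By the definition of $F$, these parts generate $\bar X$ under the $\bar\theta_j$. For $u\in H_i(X)$ we have
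$$\bar\theta_{d+1-i}u=Lu,\qquad \bar\theta_ju=0\quad\text{for }j>d+1-i .$$
The second equation holds because $w_i+j>w_{i+1}$.

So the generator of a string $[a,b]$ satisfies the defining relations of $Z_{a,b}$. We obtain a surjection of systems
$$\bigoplus_kZ_{a_k,b_k}\longrightarrow\bar X .$$
Its source has dimension $\sum_i2^{d-i}\dim H_i(X)$. Since $\dim X=\sum_i2^{d-i}h_i(X)$, part (a) follows. It also follows that the surjection is an isomorphism when $X$ is regular.

For (b), split the filtration on each $X_n$, so as to identify $X$ with $\bar X$. Then $\theta_j=\sum_{q\ge0}\theta_{j,q}$, where $\theta_{j,q}$ raises weights by $j-q$ and $\theta_{j,0}=\bar\theta_j$. Put $\theta_j(\tau)=\sum_q\tau^q\theta_{j,q}$, and let $D_\tau$ act by $\tau^p$ in weight $p$. ∎

**Lemma 2.2.** *Consider a family of systems on a fixed graded space, depending polynomially on a point of an affine space. Being regular and being $s$-Lefschetz are open conditions.*

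*Proof.* By Lemma 2.1(a), regularity is the open condition that $\dim H_i\le h_i$ for all $i$. On the regular locus each $\dim R_i$ is constant. So there the function
$$\operatorname{rank}(L^k\colon H_i\to H_{i+k})=\dim\bigl(\theta_{d+2-i-k}\cdots\theta_{d+1-i}X_i+R_{i+k}\bigr)-\dim R_{i+k}$$
is lower semicontinuous for $i+k\le d$. For $i+k>d$ the rank is always zero. ∎

**Lemma 2.3.** *Let $0\to X'\to X\to X''\to0$ be an exact sequence of systems of level $d$, with $X'$ and $X''$ regular. Then $X$ is regular, and:*

*(a) if $X'$ and $X''$ are $s$-Lefschetz, so is $X$;*

*(b) if $X$ is $s$-Lefschetz, so is $X'$.*

*Proof.* The functor $H$ is right exact, so
$$\dim H_i(X)\le h_i(X')+h_i(X'')=h_i(X).$$
By Lemma 2.1(a), equality holds. Therefore
$$0\to H(X')\to H(X)\to H(X'')\to0$$
is an exact sequence of $\mathbb C[L]$-modules. Injectivity of $L^{s-2i}$ in degree $i$ passes to extensions and to submodules. ∎

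## 3. Tensor products

We begin with one explicit computation.

**Lemma 3.1.** *Let $V=W\oplus U\oplus U'$, where the summands have dimensions $c$, $m+1$ and $m'+1$, with $c,m,m'\ge 0$. Let $\omega$ and $\omega'$ span the top exterior powers of $U$ and $U'$. Then multiplication by suitable elements of $V$ makes $X=\Lambda V/(\omega,\omega')$ an $(m+m')$-Lefschetz system of level $c+m+m'$.*

*Proof.* Multiplying Hilbert series gives
$$\sum_ih_i(X)t^i=(1+t+\dots+t^m)(1+t+\dots+t^{m'}).\tag{3.1}$$

First let $c=0$, and put $d=m+m'$. Let $\Pi_i$ be the space of polynomials in $z$ of degree at most $i$. By Hermite interpolation, we may identify $V$ with the dual space $\Pi_{d+1}^*$ in such a way that

- $U$ is spanned by the functionals $p\mapsto p^{(k)}(0)$ for $0\le k\le m$;
- $U'$ is spanned by the functionals $p\mapsto p^{(k)}(1)$ for $0\le k\le m'$.

Let $\gamma_k$ be the functional "coefficient of $z^k$", and take $\theta_j=\gamma_{d+2-j}$. Then $V/\langle\theta_1,\dots,\theta_{d+1-i}\rangle=\Pi_i^*$. So $H_i(X)$ is the quotient of $\Lambda^i\Pi_i^*$ by the multiples of the images of $\omega$ and $\omega'$.

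Since $\dim\Pi_i=i+1$, there is an isomorphism $\phi_i\colon\Lambda^i\Pi_i^*\to\Pi_i$ defined by
$$\eta\wedge v=v(\phi_i\eta)\;\gamma_i\wedge\dots\wedge\gamma_0\qquad(v\in\Pi_i^*).$$
Under these isomorphisms, left multiplication by $\theta_{d+1-i}=\gamma_{i+1}$ becomes the inclusion $\Pi_i\subset\Pi_{i+1}$.

If $i>m$, then $U$ embeds in $\Pi_i^*$, and the multiples of $\omega$ are the $\eta$ with $\eta\wedge U=0$. They therefore correspond to the polynomials in $\Pi_i$ divisible by $z^{m+1}$. This is also true for $i\le m$, when both spaces are zero. In the same way, the multiples of $\omega'$ correspond to the polynomials divisible by $(z-1)^{m'+1}$.

Homogenizing with a variable $\ell$, we get
$$H(X)\cong\mathbb C[z,\ell]\big/\bigl(z^{m+1},(\ell-z)^{m'+1}\bigr),\qquad L=\ell .$$
This is $\mathbb C[x,y]/(x^{m+1},y^{m'+1})$ with $L=x+y$. Its Hilbert series is (3.1). By the Clebsch–Gordan rule, its strings are $[k,m+m'-k]$ for $0\le k\le\min(m,m')$. This settles the case $c=0$.

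For $c>0$, take a basis of $W$ followed by the sequence just constructed. For $i\le m+m'+1$, all of $W$ is divided out in forming $H_i$, so these spaces and the maps between them are unchanged. For larger $i$, we divide out $c+m+m'+1-i$ basis vectors of $W$. The resulting quotient has top degree $i-1$, so $H_i=0$. ∎

Let $(X,\theta)$ and $(X',\theta')$ be systems of levels $d$ and $d'$. Their operators act on $X\otimes X'$ by
$$\theta_j(x\otimes x')=\theta_jx\otimes x',\qquad \theta'_k(x\otimes x')=(-1)^{\deg x}x\otimes\theta'_kx'.$$
All of these operators anticommute.

**Proposition 3.2.** *Suppose $X$ is $s$-Lefschetz and $X'$ is $s'$-Lefschetz. Then some sequence of linear combinations of the $\theta_j$ and $\theta'_k$ makes $X\otimes X'$ an $(s+s')$-Lefschetz system of level $d+d'$.*

*Proof.* A sequence of $d+d'+1$ such combinations is given by a coefficient matrix of size $(d+d'+1)\times(d+d'+2)$.

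Suppose first that $X=Z_{a,b}$ and $X'=Z_{a',b'}$. Their tensor product is the $(a+a')$-fold shift of the algebra in Lemma 3.1, with
$$m=b-a,\qquad m'=b'-a',\qquad c=(d-b)+(d'-b').$$
Every element of $V$ acts as a combination of the given operators. Moreover,
$$m+m'+2(a+a')=(a+b)+(a'+b')\ge s+s'.$$
So some coefficient matrix works. By Lemma 2.2, a generic one works.

In general, take the families $\theta(\tau)$ and $\theta'(\tau)$ of Lemma 2.1(b). At $\tau=0$, the tensor product is a finite direct sum of products of the kind just treated. A generic coefficient matrix works for all summands at once. Fix such a matrix. By Lemma 2.2, it also works for some $\tau\ne0$.

Conjugation by $D_\tau\otimes D'_\tau$ turns $\theta_j(\tau)$ and $\theta'_k(\tau)$ into scalar multiples of $\theta_j$ and $\theta'_k$. This gives the required sequence. ∎

## 4. Orlik–Solomon algebras

All matroids below have nonempty ground sets.

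### Parallel connections

Let $M_1$ and $M_2$ have ground sets with $E_1\cap E_2=\{e\}$, where $e$ is neither a loop nor a coloop of either matroid. The *parallel connection* $P(M_1,M_2)$ is a matroid on $E_1\cup E_2$ of rank $r(M_1)+r(M_2)-1$. Its circuits are those of $M_1$, those of $M_2$, and the sets $(C_1\cup C_2)-e$, where $C_i$ is a circuit of $M_i$ containing $e$.

We use three standard facts; see [Br1] and [Ox, §§4.3, 7.1].

- **(M1)** $P(M_1,M_2)$ is connected if and only if $M_1$ and $M_2$ are connected.
- **(M2)** If $N$ is connected and $N/e=K_1\oplus K_2$, then $N=P(N_1,N_2)$ with basepoint $e$ and with $N_i/e=K_i$.
- **(M3)** If $N$ is connected and $N/e$ is disconnected, then $N\setminus e$ is connected.

### The reduced algebra

Let $V_E=\{\sum_{e\in E}c_ex_e:\sum_e c_e=0\}$. For a circuit $C$ and an element $c_0\in C$, put
$$\omega_C=\prod_{c\in C-c_0}(x_c-x_{c_0})\in\Lambda V_E .$$
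Up to sign, this depends only on $C$. The Orlik–Solomon algebra and its reduced version are
$$A(M)=\Lambda(x_e:e\in E)/(\omega_C)_C,\qquad B(M)=\Lambda V_E/(\omega_C)_C .$$
Both are zero if $M$ has a loop. For any $e\in E$ we have $A(M)=\Lambda(x_e)\otimes B(M)$.

The monomials indexed by the faces of $BC(M)$ form a basis of $A(M)$ [Bj, §7.10]. So if $M$ is loopless of rank $r$, then $B(M)$ has Hilbert series $\sum_ih_i(M)\,t^i(1+t)^{r-1-i}$. Thus **each sequence $\theta\in V_E^{\,r}$ makes $B(M)$ a system of level $r-1$, and $h_i(B(M))=h_i(M)$.**

We need three known structural facts. Tensor products of algebras are graded-commutative.

**(O1)** $B(M_1\oplus M_2)=B(M_1)\otimes B(M_2)\otimes\Lambda(y)$.

Indeed, $V_E=V_{E_1}\oplus V_{E_2}\oplus\mathbb Cy$, where $y=x_{e_1}-x_{e_2}$ with $e_i\in E_i$, and every circuit lies in $E_1$ or in $E_2$.

**(O2)** $B(P(M_1,M_2))=B(M_1)\otimes B(M_2)$; compare [EF].

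Here $V_E=V_{E_1}\oplus V_{E_2}$. Put $z_c=x_c-x_e$. If $e\in C_i$, then $\omega_{C_i}=\pm\prod_{c\in C_i-e}z_c$. For $C=(C_1\cup C_2)-e$, the element $\omega_C$ is a signed sum of products of all but one of the $z_c$ with $c\in C$. Each such product is divisible by $\omega_{C_1}$ or by $\omega_{C_2}$. So these circuits give no new relations.

**(O3)** If $M$ is loopless and $e$ is not a coloop, there is an exact sequence of graded $\Lambda V_{E-e}$-modules
$$0\to B(M\setminus e)\to B(M)\to B(M/e)(-1)\to0 .$$

For $A$ in place of $B$, this is the usual deletion–contraction sequence [OT, §3.1]. The second map is $\alpha+\beta x_e\mapsto\beta$, where $\alpha$ and $\beta$ do not involve $x_e$. Exactness for arbitrary matroids follows from the monomial bases, with $e$ ordered last. Now fix $e'\ne e$. All three terms are free over $\Lambda(x_{e'})$, so the sequence remains exact modulo $x_{e'}$. This gives (O3).

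**Lemma 4.1.** *For loopless $M$, a generic sequence in $V_E$ makes $B(M)$ regular.*

*Proof.* By Lemma 2.2, it suffices to find one such sequence. If every element is a coloop, then $B(M)=\Lambda V_E$ is the standard system $Z_{0,0}$ for a suitable sequence.

Otherwise, let $e$ be an element that is not a coloop. By induction on $|E|$, a generic sequence in $V_{E-e}$ makes both ends of (O3) regular. (The zero system is regular.) Now apply Lemma 2.3. ∎

This lemma is close in spirit to the homological results of Eisenbud, Popescu and Yuzvinsky [EPY].

## 5. The Lefschetz theorem

**Theorem 5.1.** *For every loopless matroid $M$, a generic sequence in $V_E$ makes $B(M)$ an $s(M)$-Lefschetz system.*

Call $M$ *good* if some sequence in $V_E$ makes $B(M)$ an $s(M)$-Lefschetz system. By Lemma 2.2, the theorem says that every loopless matroid is good.

Let $M$ be connected with at least two elements, so that $s(M)=r(M)-1$. Call $M$ *good away from $e$* if such a sequence can be chosen in the hyperplane $V_{E-e}\subset V_E$. In that case a generic sequence in $V_{E-e}$ works.

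**Lemma 5.2.** *Let $N$ be connected with at least two elements, and let $e$ be an element of $N$.*

*(a) Suppose $N\setminus e$ is connected and good. Suppose also that $N/e$ either has a loop, or is good and has at most two components. Then $N$ is good away from $e$.*

*(b) Suppose $N=P(N_1,N_2)$ with basepoint $e$, where $N_1$ is good away from $e$ and $N_2$ is good. Then $N$ is good away from $e$.*

*(c) If $N$ is good away from $e$, then $N\setminus e$ is good.*

*Proof.* Let $N$ have ground set $E$ and rank $r$.

(a) Take a generic sequence in $V_{E-e}$. Then $B(N\setminus e)$ is $(r-1)$-Lefschetz. If $N/e$ has a loop, then $B(N/e)=0$. Otherwise $s(N/e)\ge r-3$, so the shift $B(N/e)(-1)$ is $(r-1)$-Lefschetz. Apply Lemma 2.3(a) to (O3).

(b) By (M1), $s(N)=s(N_1)+s(N_2)$. By (O2) and Proposition 3.2, there is an $s(N)$-Lefschetz sequence for $B(N)$ of the form
$$u_j+v_j,\qquad u_j\in V_{E_1-e},\quad v_j\in V_{E_2}.$$
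Let $\rho_j$ be the coefficient of $x_e$ in $v_j$. Choose $e'\in E_1-e$ and put $w=x_e-x_{e'}\in V_{E_1}$. By Lemma 2.2, the sequence
$$(u_j-\tau\rho_jw)+v_j$$
is $s(N)$-Lefschetz for some $\tau\ne0$.

By (O2), there is an automorphism of $B(N)$ that fixes $V_{E_1}$ and multiplies $V_{E_2}$ by $\tau$. Applying it gives the $s(N)$-Lefschetz sequence
$$u_j-\tau\rho_jw+\tau v_j .$$
In each of these forms the coefficient of $x_e$ is zero.

(c) Take a generic sequence in $V_{E-e}$. Both ends of (O3) are regular by Lemma 4.1, and the middle term is $(r-1)$-Lefschetz. By Lemma 2.3(b), so is $B(N\setminus e)$. Finally, $s(N\setminus e)\le r-1$. ∎

The next lemma is the standard last step of an ear decomposition.

**Lemma 5.3.** *Let $M$ be a connected matroid on $E$ with $|E|\ge2$. Then $M=P(N,Q)\setminus e$, where $e$ is the basepoint, the ground set of $Q$ is a circuit, $N$ and $N\setminus e$ are connected, and $2\le|E(N)|\le|E|$.*

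*Proof.* Let $E_0$ be maximal among the nonempty proper subsets of $E$ with $M|E_0$ connected. Such subsets exist, since singletons qualify. Put $S=E-E_0$.

If a circuit $C$ meets both $E_0$ and $S$, then $M|(E_0\cup C)$ is connected. By maximality, $S\subsetneq C$. Such a circuit exists because $M$ is connected, so $S$ is independent. Hence every circuit that meets $S$ properly contains $S$.

Contract all but one element of $S$, and rename the remaining element $e$, where $e\notin E$. Call the result $N$. Its circuits are those of $M|E_0$, together with the sets $(C-S)\cup e$ for circuits $C\supset S$ of $M$. So $N\setminus e=M|E_0$, and $N$ is connected.

Let $Q$ be the matroid on $S\cup e$ whose only circuit is $S\cup e$. The circuits of $P(N,Q)$ that avoid $e$ are exactly the circuits of $M$. ∎

*Proof of Theorem 5.1.* A single coloop is good, since its reduced algebra is $Z_{0,0}$ of level $0$. A circuit with $d+2$ elements, $d\ge 0$, is good, since its reduced algebra is $Z_{0,d}$ of level $d$. We now use induction on $|E|$.

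Suppose $M=M_1\oplus M_2$. Then $s(M)=s(M_1)+s(M_2)$. The factor $\Lambda(y)$ in (O1) is the system $Z_{0,0}$ of level $1$, which is $0$-Lefschetz. So $M$ is good by induction and Proposition 3.2.

Now let $M$ be connected with $|E|\ge2$, and write $M=P(N,Q)\setminus e$ as in Lemma 5.3. We claim that $N$ is good away from $e$.

*Case 1: $N/e$ has a loop or has at most two components.* The matroids $N\setminus e$ and $N/e$ have fewer than $|E|$ elements. The claim follows from induction and Lemma 5.2(a).

*Case 2: $N/e$ is loopless and has at least three components.* Write $N/e=K_1\oplus K_2$, where $K_1$ has exactly two components. By (M2) and (M1), $N=P(N_1,N_2)$ with $N_i$ connected and $N_i/e=K_i$. By (M3), $N_1\setminus e$ is connected. The matroids $N_1\setminus e$, $N_1/e$ and $N_2$ are good by induction. So $N_1$ is good away from $e$ by Lemma 5.2(a), and then so is $N$ by Lemma 5.2(b).

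This proves the claim. Since $Q$ is good, Lemma 5.2(b) shows that $P(N,Q)$ is good away from $e$. By Lemma 5.2(c), $M$ is good. ∎

## 6. Proofs of Theorems A and B

We use the basic theorem on exterior algebraic shifting [Ka], [AHH, §1], in the following form.

Let $X=\Lambda V/I$, where $I$ is a proper graded ideal and $\dim V=n$. Order the subsets of $[n]$ of each given size lexicographically, so that $T'<T$ if $\min(T\triangle T')\in T'$. For a basis $\theta_1,\dots,\theta_n$ of $V$, put
$$\Delta=\bigl\{T\subseteq[n]:\ \theta_T\notin\operatorname{span}\{\theta_{T'}:T'<T\}\text{ in }X\bigr\}.$$
*For a generic basis, $\Delta$ is a shifted simplicial complex.* That is, $\Delta$ is closed under taking subsets and under replacing an element by a smaller one. This is the statement that the generic initial ideal of $I$ is strongly stable.

The passage from sets to monomials below is a standard device in shifting theory; see [Ka].

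*Proof of Theorem A.* Let $X=B(M)$ and $d=r-1$, so that $s\le d$. Write $X=\Lambda V/I$. After adding new variables to both $V$ and $I$, we may assume $n=\dim V\ge d+1$. By Theorem 5.1, we can choose a basis of $V$ such that $\Delta$ is shifted and $\theta_1,\dots,\theta_{d+1}$ make $X$ an $s$-Lefschetz system.

For $0\le i\le d$ let
$$\mathcal T_i=\{T\in\Delta:\ |T|=i,\ T\cap[d+1-i]=\emptyset\}.$$
The $i$-sets that meet $[d+1-i]$ form a lexicographic initial segment, and their monomials span $R_i$. Therefore $|\mathcal T_i|=\dim H_i(X)=h_i$.

For $0\le k\le i$, put $J=\{d+2-i,\dots,d+1-i+k\}$. The $i$-sets that meet $[d+1-i]$ or contain $J$ also form an initial segment. Their monomials span $R_i+\theta_JX_{i-k}$. Therefore
$$\#\{T\in\mathcal T_i:\ J\subseteq T\}=\operatorname{rank}\bigl(L^k\colon H_{i-k}\to H_i\bigr).\tag{6.1}$$

To $T=\{t_1<\dots<t_i\}\in\mathcal T_i$ assign the monomial
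$$u_T=\prod_{p=1}^iy_{\,t_p-(d+1-i+p)} .$$
The indices are nonnegative and weakly increasing, so $u_T$ determines $T$. Let $\Gamma$ be the set of all these monomials. It has $h_i$ members of degree $i$.

We check that $\Gamma$ is an order ideal. Deleting the $p$-th factor of $u_T$ gives the monomial assigned to
$$T'=\{t_1+1,\dots,t_{p-1}+1,t_{p+1},\dots,t_i\}.$$
This set misses $[d+2-i]$, and it is componentwise at most $\{t_2,\dots,t_i\}\in\Delta$. Since $\Delta$ is shifted, $T'\in\mathcal T_{i-1}$.

Next, $y_0^k$ divides $u_T$ exactly when $J\subseteq T$. Let $i\le s/2$. By (6.1) and the Lefschetz property, exactly $h_i$ monomials of $\Gamma$ of degree $s-i$ are divisible by $y_0^{s-2i}$. Dividing them by $y_0^{s-2i}$ gives $h_i$ distinct monomials of $\Gamma$ of degree $i$, and hence all of them. This proves the stated property of $\Gamma$.

Multiplication by $y_0^{j-i}$ now gives $h_i\le h_j$ for $i\le j\le s-i$, which includes (1) and (2). For $1\le i\le\lceil s/2\rceil$, multiplication by $y_0$ sends every monomial of $\Gamma$ of degree $i-1$ into $\Gamma$. So $g_i$ counts the monomials of $\Gamma$ of degree $i$ that are not divisible by $y_0$. The monomials of $\Gamma$ not divisible by $y_0$ form an order ideal, and (3) follows from Macaulay's theorem. ∎

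*Proof of Theorem B.* Every circuit $C$ of $M$ contains a circuit $C'$ of $M'$, and $\omega_{C'}$ divides $\omega_C$. So there is a surjection $B(M)\to B(M')$ of $\Lambda V_E$-modules.

Take a generic sequence in $V_E$. Both systems have level $r-1$. The first is $s$-Lefschetz by Theorem 5.1, and the second is regular by Lemma 4.1. Let $K$ be the kernel of the induced surjection $H(B(M))\to H(B(M'))$. It is a graded $\mathbb C[L]$-submodule with $\dim K_i=\delta_i$. For $i\le j\le s-i$, the map $L^{j-i}$ is injective on $H_i(B(M))$, so it embeds $K_i$ in $K_j$. ∎

## 7. Why the Orlik–Terao algebra does not suffice

Let $n\ge5$ and consider the graphic arrangement of $K_{2,n}$, for which $r=n+1$ and $s=n$. By [PS], its Orlik–Terao ideal is generated by the circuit relations. These are the $2\times2$ minors of
$$\begin{pmatrix}\lambda_1&\cdots&\lambda_n\\ q_1&\cdots&q_n\end{pmatrix},\qquad \lambda_i=x_i+y_i,\quad q_i=x_iy_i .$$

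Modulo any linear system of parameters, $n-1$ variables remain. The images of the $\lambda_i$ span all linear forms, because the quotient by the minors is Artinian. They satisfy a nontrivial relation $\sum_ic_i\lambda_i=0$. Modulo the minors, the quadric $q=\sum_ic_iq_i$ is then killed by every $\lambda_j$.

This quadric is nonzero. Otherwise a column operation would produce a zero column, and the minors would generate an ideal of height at most $n-2$. Since the minors are cubics, $q$ is a nonzero socle element of degree $2$. So no linear form $\ell$ makes $\ell^{s-4}$ injective in degree $2$.

Thus Swartz's example rules out a Lefschetz element for the Orlik–Terao algebra as well as for the face ring, although Theorem 5.1 holds for it.

## References

- [ADH] F. Ardila, G. Denham, J. Huh, *Lagrangian geometry of matroids*, J. Amer. Math. Soc. 36 (2023), 727–794.
- [AHH] A. Aramova, J. Herzog, T. Hibi, *Gotzmann theorems for exterior algebras and combinatorics*, J. Algebra 191 (1997), 174–211.
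- [Bj] A. Björner, *The homology and shellability of matroids and geometric lattices*, in Matroid Applications, Cambridge Univ. Press, 1992, 226–283.
- [Br1] T. Brylawski, *A combinatorial model for series-parallel networks*, Trans. Amer. Math. Soc. 154 (1971), 1–22.
- [Br2] T. Brylawski, *The broken-circuit complex*, Trans. Amer. Math. Soc. 234 (1977), 417–433.
- [Ch] M. K. Chari, *Two decompositions in topological combinatorics with applications to matroid complexes*, Trans. Amer. Math. Soc. 349 (1997), 3925–3943.
- [EF] C. Eschenbrenner, M. Falk, *Orlik–Solomon algebras and Tutte polynomials*, J. Algebraic Combin. 10 (1999), 189–199.
- [EPY] D. Eisenbud, S. Popescu, S. Yuzvinsky, *Hyperplane arrangement cohomology and monomials in the exterior algebra*, Trans. Amer. Math. Soc. 355 (2003), 4365–4383.
- [HS] T. Hausel, B. Sturmfels, *Toric hyperkähler varieties*, Doc. Math. 7 (2002), 495–534.
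- [Hu] J. Huh, *h-vectors of matroids and logarithmic concavity*, Adv. Math. 270 (2015), 49–59.
- [JL] M. Juhnke-Kubitzke, D. V. Le, *Flawlessness of h-vectors of broken circuit complexes*, Int. Math. Res. Not. (2018); arXiv:1604.02938.
- [Ka] G. Kalai, *Algebraic shifting*, Adv. Stud. Pure Math. 33 (2002), 121–163.
- [Le] D. V. Le, *On the Gorensteinness of broken circuit complexes and Orlik–Terao ideals*, J. Combin. Theory Ser. A 123 (2014); arXiv:1305.5795.
- [Mu] S. Murai, *Algebraic shifting of strongly edge decomposable spheres*, J. Combin. Theory Ser. A 117 (2010), 1–16.
- [OT] P. Orlik, H. Terao, *Arrangements of Hyperplanes*, Springer, 1992.
- [Ox] J. Oxley, *Matroid Theory*, 2nd ed., Oxford Univ. Press, 2011.
- [PS] N. Proudfoot, D. Speyer, *A broken circuit ring*, Beiträge Algebra Geom. 47 (2006), 161–166.
- [St] R. P. Stanley, *A monotonicity property of $h$-vectors and $h^\ast$-vectors*, European J. Combin. 14 (1993), 251–258.
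- [Sw] E. Swartz, *g-elements of matroid complexes*, J. Combin. Theory Ser. B 88 (2003), 369–375.
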